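\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newcommand\EE{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\ve{\varepsilon}
\newcommand\mc[1]{{\mathcal #1}}
\newcommand\su{{\mathsf u}}
\newcommand\sv{{\mathsf v}}
\newcommand\sw{{\mathsf w}}

\begin{document}

\title[Exclusion with long jumps on the coexistence line]{The steady state of the asymmetric exclusion process with long jumps on the coexistence line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the asymmetric exclusion process with long jumps on $\{1,\dots,N-1\}$, coupled to infinitely extended reservoirs with densities $\alpha<1/2$ and $\beta=1-\alpha$. On this coexistence line every step profile from $\alpha$ to $\beta$ is a stationary solution of the hydrodynamic equation, so hydrodynamics does not determine the steady state. We determine it without using any exact solution. It consists of one sharp shock, and the law of its position depends on the tail $|z|^{-1-\gamma}$ of the jumps. This law is uniform for $\gamma>2$ and for finite range jumps, it is an explicit Beta law for $\gamma=2$, and it is concentrated at the centre for $1<\gamma<2$. For $\gamma\ge2$ the shock converges on the time scale $N^2$ to a diffusion, as predicted by domain wall theory.
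\end{abstract}

\keywords{Exclusion with long jumps, Non-equilibrium steady state, Shocks, Domain wall theory, Relative entropy.}
\maketitle

\section{Introduction}

The exclusion process in contact with two reservoirs is a basic example of a system kept out of equilibrium. Bernardin, Gon\c calves and Jim\'enez-Oviedo \cite{BGJ} considered symmetric long jumps with finite variance and infinitely extended reservoirs. They found five hydrodynamic regimes, and their analysis was later extended to infinite variance \cite{BGJ2,BCGS}. Among the directions they point to are the removal of the symmetry assumption and the study of the steady states. This paper concerns the steady state when the jumps have a drift $m>0$.

The hydrodynamic equation is then the Burgers equation with flux $j(r)=mr(1-r)$. There are three phases, found by Liggett \cite{L1,L2}; see also \cite{Ba}. The low and high density phases meet along the \emph{coexistence line} $\alpha<1/2$, $\beta=1-\alpha$, where the transition is of first order. On this line a shock from $\alpha$ to $\beta$ can stand anywhere, and its position is selected on a longer time scale. Domain wall theory \cite{KSKS} postulates that the shock performs a random walk confined to the box.

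For nearest-neighbour jumps the steady state is exactly solvable and the shock is uniformly distributed \cite{DEHP,SD,L3}. Finer results for that model are in \cite{WWY,SY}, and shocks on $\mathbb Z$ are studied in \cite{ABL,FF}. To our knowledge the steady state on the coexistence line had not been determined for exclusion with jumps of longer range. For jumps with tail $z^{-1-\gamma}$, Szavits-Nossan and Uzelac \cite{SU} predicted, from simulations and a domain wall approximation, that the shock is localized when $1<\gamma<2$.

We prove that the steady state is always a single sharp shock, and we find three regimes for its position. If the tails are $o(|z|^{-3})$, the shock is a reflected Brownian motion and its position is uniform. If they are of order $|z|^{-3}$, the reservoirs repel the shock with a force that is singular at the boundary, and its position has a Beta law. If they are heavier, this force confines the shock to the centre. The force has the same origin as the singular reaction term of \cite{BGJ}.

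The main difficulty is one of precision. We must show that a reservoir does not feel a distant shock, except through direct jumps, up to an error $o(N^{1-\gamma})$ in the current. For finite range jumps the admissible error is $o(1/N)$. Attractiveness alone gives no control of this kind on isolated second class particles. We obtain it from a weighted entropy estimate, which expresses that information is carried away from the reservoir along characteristics.

Localized entropy estimates go back to Fritz \cite{Fr}. Our comparison with a family of Bernoulli processes follows Rezakhanlou \cite{Re}. The inversion count of Section \ref{sec:sharp} is in the spirit of Glimm's interaction potential \cite{Gl} and of \cite{BM}. Quadratic terms are replaced by block averages as in \cite{GJ}.

Section \ref{sec:results} contains the model and the theorem, and Section \ref{sec:heur} explains the form of the limit. In Section \ref{sec:sharp} we show that the shock is sharp. Section \ref{sec:RL} proves the replacement lemma for the action of the reservoirs, and Section \ref{sec:fluct} identifies the noise. Tightness and the characterization of limit points are in Section \ref{sec:limit}. Uniqueness of the limit is proved in Appendix \ref{app}.

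\section{Statement of results}\label{sec:results}

\subsection{The model}
Let $p$ be a probability on $\mathbb Z\setminus\{0\}$ and put $s(z)=p(z)+p(-z)$. We make three assumptions.
\begin{itemize}
\item[(H1)] There are $\gamma\in(1,2]$ and $c_\pm\ge0$ such that $z^{1+\gamma}p(\pm z)\to c_\pm$ as $z\to+\infty$. If $\gamma<2$, then $c_++c_->0$.
\item[(H2)] $m=\sum_z zp(z)>0$.
\item[(H3)] $\sum_{k\ge z}s(k)\le Czs(z)$ for all $z\ge1$.
\end{itemize}
Tails lighter than $|z|^{-3}$ are encoded by $\gamma=2$, $c_\pm=0$. The assumptions thus cover every asymmetric power law with finite positive mean. They also cover every finite range law with positive mean for which the support of $s$ in $\mathbb N$ is an interval starting at $1$. By (H3), $s(1)>0$. If $\gamma<2$, then also $s(z)\ge cz^{-1-\gamma}$ for all $z\ge 1$.

Fix $\alpha\in(0,1/2)$ and $\beta=1-\alpha$. Let $\Lambda_N=\{1,\dots,N-1\}$ and $p_\pm(x)=\sum_{z\ge x}p(\pm z)$. The process $\eta(t)\in\{0,1\}^{\Lambda_N}$ has generator
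\begin{align*}
L_Nf(\eta)={}&\sum_{x,y\in\Lambda_N}p(y-x)\eta_x(1-\eta_y)[f(\sigma^{x,y}\eta)-f(\eta)]\\
&+\sum_{x\in\Lambda_N}\big[\alpha p_+(x)(1-\eta_x)+(1-\alpha)p_-(x)\eta_x\big][f(\sigma^x\eta)-f(\eta)]\\
&+\sum_{x\in\Lambda_N}\big[\beta p_-(N-x)(1-\eta_x)+(1-\beta)p_+(N-x)\eta_x\big][f(\sigma^x\eta)-f(\eta)],
\end{align*}
where $\sigma^{x,y}$ exchanges two occupation variables and $\sigma^x$ flips one. For symmetric $p$ this is the generator of \cite{BGJ} with $\kappa=1$ and $\theta=0$. The chain is irreducible. We denote by $\mu_N$ its steady state, and by $J_N$ the stationary mean current out of the left reservoir.

Write $\Delta=\beta-\alpha$, $\chi=\alpha\beta$ and $v=j'(\alpha)=m\Delta$. We define the position of the shock through the mass:
\[
S=S(\eta)=\frac1\Delta\Big(\beta-\frac1N\sum_{x\in\Lambda_N}\eta_x\Big).
\]

\subsection{The limiting diffusion}
Set
\[
A=\frac{\alpha c_++\beta c_-}{\gamma(\gamma-1)},\qquad b(q)=A\big(q^{1-\gamma}-(1-q)^{1-\gamma}\big),\qquad \sigma^2=\frac{2m\alpha\beta}{\beta-\alpha},
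\]
with the convention $b(0)=b(1)=0$. Let $\mc C$ be the set of $F\in C^3([0,1])$ with $F'(0)=F'(1)=0$.

\begin{definition}\label{def:wall}
Let $\gamma=2$. A \emph{domain wall diffusion} is a stationary continuous process $(\mathbf S_t)$ in $[0,1]$ such that, for all $F\in\mc C$,
\[
F(\mathbf S_t)-\int_0^t\big(\tfrac{\sigma^2}2F''+bF'\big)(\mathbf S_u)\,du
\]
is a martingale.
\end{definition}

Its law is unique (Appendix \ref{app}). For $A=0$ it is Brownian motion reflected at $0$ and $1$.

\subsection{The steady state}
An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-k})$ for every $k$. Let $\rho^S=\alpha\mathbf 1_{(-\infty,S]}+\beta\mathbf 1_{(S,\infty)}$.

\begin{thm}\label{thm}
Assume (H1)--(H3), and start the process from $\mu_N$.
\begin{enumerate}
\item[(i)] There is $c>0$ such that, w.o.p.,
\[
\max_{k<N}\Big|\sum_{x\le k}\big(\eta_x-\rho^S(x/N)\big)\Big|\le N^{1-c}.
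\]
\item[(ii)] If $\gamma<2$, then $S\to1/2$ in probability.
\item[(iii)] If $\gamma=2$, then $(S(\eta(tN^2)))_{t\ge0}$ converges in law, locally uniformly in time, to the domain wall diffusion. In particular $S$ converges to the law with density proportional to
\[
[q(1-q)]^\vartheta,\qquad \vartheta=\frac{2A}{\sigma^2}=\frac{(\beta-\alpha)(\alpha c_++\beta c_-)}{2m\alpha\beta}.
\]
\item[(iv)] If $\gamma=2$ and $c_\pm=0$, this law is uniform and
\[
J_N=m\alpha(1-\alpha)\Big(1-\frac1N+o\Big(\frac1N\Big)\Big).
\]
\end{enumerate}
\end{thm}

\subsection{Complementary remarks}
By (i), the empirical measure under $\mu_N$ converges in law to $\rho^{\mathbf S}(q)dq$, where $\mathbf S$ has the limiting law of $S$. The mean profile is therefore $\alpha+\Delta\PP(\mathbf S<q)$. It is linear for light tails, an incomplete Beta function for tails of order $|z|^{-3}$, and a step for heavier tails.

We use that each reservoir is compatible with a Bernoulli measure. Reservoirs multiplied by a factor $\kappa N^{-\theta}\neq1$ are not covered, nor are jump laws with gaps in the support of $s$.

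\medskip
\noindent{\bf Notations:} $f\lesssim g$ means $f\le Cg$ with $C$ independent of $N$, and $f\asymp g$ means $f\lesssim g\lesssim f$. The Bernoulli product measure with density $r$ is $\nu_r$.

\section{Heuristics for the motion of the shock}\label{sec:heur}

We first set up an exact decomposition. Give each ordered pair $(x,y)$ with at least one endpoint in $\Lambda_N$ a Poisson clock of rate $p(y-x)$, and give each ring an independent uniform mark. At a ring, an endpoint outside $\Lambda_N$ counts as occupied if the mark is below the density of its reservoir. A particle then jumps from $x$ to $y$ if it can.

Let $\xi^r$ be the process driven by the same clocks with both reservoirs at density $r$. It preserves $\nu_r$. The coupling preserves order. So, for any finite set of levels $r\in[\alpha,\beta]$, we can take a stationary version of all these processes in which $\xi^r$ increases with $r$ and
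\[
\xi^\alpha\le\eta\le\xi^\beta .
\]
The total rate of the clocks is $O(N)$. A property of the configuration that holds w.o.p. therefore holds w.o.p. simultaneously at all times up to $N^3$. The map $\eta_x\mapsto1-\eta_{N-x}$ preserves the model and exchanges its two ends; we refer to it as \emph{symmetry}.

Let $Q^-_t(\zeta)$ and $Q^+_t(\zeta)$ be the net numbers of particles that a process $\zeta$ receives from the left and from the right reservoir. Then
\[
U^-_t=Q_t^-(\xi^\alpha)-Q^-_t(\eta),\qquad U^+_t=Q^+_t(\eta)-Q^+_t(\xi^\beta)
\]
are counting processes. With $a_x=\alpha p_+(x)+\beta p_-(x)$, their intensities are
\[
\lambda^-=\sum_xa_x(\eta_x-\xi^\alpha_x),\qquad\lambda^+=\sum_xa_{N-x}(\xi^\beta_x-\eta_x).
\]
The process $W_t=Q^-_t(\xi^\alpha)+Q^+_t(\xi^\beta)$ has mean zero by symmetry. Conservation of mass gives
\begin{equation}\label{dec}
\Delta N(S_t-S_0)=-W_t+U_t^--U^+_t .
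\end{equation}

The rest of this section is only a guide. Suppose that $\eta$ equals $\xi^\alpha$ to the left of $NS$ and $\xi^\beta$ to the right. Then $\lambda^-\approx\Delta AN^{1-\gamma}(S^{1-\gamma}-1)$, so $S$ has drift $N^{-\gamma}b(S)$. The fluctuations of each reservoir current are carried into the bulk at speed $v$, so $W_t$ should have variance $2\chi vt$. Drift and noise are then comparable exactly when $\gamma=2$, and $2\chi v/\Delta^2=\sigma^2$.

\section{Sharpness of the shock}\label{sec:sharp}

Put $c_1=(\gamma-1)/3$ and
\[
\Theta(\zeta)=\sum_x(N-x)\zeta_x,\qquad \mc J(\zeta)=\sum_{x,y\in\Lambda_N}(y-x)p(y-x)\zeta_x(1-\zeta_y).
\]

\begin{lem}\label{lem:cur}
W.o.p., for all $t\le N^2$ and each of the coupled processes $\zeta$,
\begin{equation}\label{cur}
Q^-_t(\zeta)=\frac{\Theta(\zeta(t))-\Theta(\zeta(0))}N+\frac1N\int_0^t\mc J(\zeta(u))\,du+O(N^{2/3}+tN^{-c_1}).
\end{equation}
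Moreover $Q^-_t(\xi^r)$ and $-Q^+_t(\xi^r)$ both equal $j(r)t+O(N^{2/3}+tN^{-c_1})$.
\end{lem}

\begin{proof}
Identify the two reservoirs with the sites $0$ and $N$. Each jump changes $NQ^--\Theta$ by its displacement. The compensator of the total displacement is $\int_0^t\mc J\,du+O(tN^{2-\gamma}\log N)$. The associated martingale has jumps at most $N$ and bracket $O(tN^{3-\gamma}\log N)$. Freedman's inequality gives \eqref{cur}.

Under $\nu_r$, McDiarmid's inequality shows that w.o.p. $\Theta/N$, $\mc J$ and the mass are within $N^{2/3}$ of their means. The mean of $\mc J$ is $Nj(r)+O(N^{2-\gamma}\log N)$. The second claim follows.
\end{proof}

Fix a level $r$. Call $x$ \emph{positive} if $\eta_x>\xi^r_x$ and \emph{negative} if $\eta_x<\xi_x^r$. Let $I$ be the number of pairs $x<y$ with $x$ positive and $y$ negative. Given a cut $k$, the positive sites $x\le k$ and the negative sites $x>k$ are called \emph{misplaced}. Let $e$ be the minimum over $k$ of the number of misplaced sites.

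Every pair counted in $I$ contains a misplaced site. There is also a cut with equally many misplaced sites of each sign. Hence
\begin{equation}\label{eI}
I/N\le e\le2\sqrt I .
\end{equation}
Define $\gamma_*=\max\{1/(2\gamma-1),\,2-\gamma\}<1$.

\begin{lem}\label{lem:inv}
Let $0<\kappa<c_1$ and $\min(r-\alpha,\beta-r)\gtrsim N^{-\kappa}$. Then w.o.p. $I\le N^{1+\gamma_*+7\kappa}$.
\end{lem}

\begin{proof}
A discrepancy moves from $x$ to $y$ at rate at most $s(y-x)$. Two opposite discrepancies at $x$ and $y$ annihilate at rate $s(y-x)$. The left reservoir creates only negative discrepancies, and the right one only positive discrepancies.

Let $D_t$ count three kinds of events: annihilations, removals of a negative discrepancy by the right reservoir, and removals of a positive one by the left reservoir. Counting negative discrepancies gives
\[
D_t\ge Q^-_t(\xi^r)-Q^-_t(\eta)-N\ge Q^-_t(\xi^r)-Q^-_t(\xi^\alpha)-N .
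\]
Take $T=N^{1+2\kappa}$. By Lemma \ref{lem:cur}, $D_T\gtrsim N^{1+\kappa}$ w.o.p. Also $D_T\lesssim T$ w.o.p., since the reservoir clocks have bounded total rate.

Placing the cut at the site of the event, we see that an event counted by $D$ lowers $I$ by at least $e-z$. Here $z=2|x-y|$ for an annihilation, and $z$ is the distance to the reservoir for a removal. Let $V_t$ be the sum of these numbers $z$ and of all the upward jumps of $I$. By \eqref{eI},
\begin{equation}\label{IV}
I_T\le N^2(1-1/N)^{D_T}+V_T .
\end{equation}

The count $I$ increases only when a discrepancy is created or jumps over one of opposite sign. So the intensity of $V$, weighted by jump sizes, is at most a constant times
\[
N^{2-\gamma}\log N+\sum_{x\text{ positive},\ y\text{ negative}}\Big(\sum_{k\ge|x-y|}s(k)+|x-y|\,s(x-y)\Big).
\]
Let $R\ge1$. By (H3), the pairs with $|x-y|\le R$ contribute at most $CR$ times the annihilation rate. Each of the other pairs contributes at most $C|x-y|^{-\gamma}$. For an optimal cut, those containing a misplaced site give $O(eR^{1-\gamma})$. The remaining ones straddle the cut and give $O(N^{2-\gamma}\log N)$.

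The jumps of $V$ are at most $2N$. The usual exponential supermartingales show that, w.o.p., $V_T$ is at most twice its compensator plus $N^{1+\kappa}$. They also show that the integrated annihilation rate is at most $2D_T+N^\kappa$.

Suppose that $e\le\bar e$ w.o.p., and choose $R=\bar e^{1/\gamma}$. Then \eqref{IV} and stationarity give, w.o.p.,
\[
I\lesssim N^{1+2\kappa}\big(\bar e^{1/\gamma}+N^{2-\gamma}\log N\big).
\]
By \eqref{eI}, a bound $I\le N^{1+g}$ therefore implies the same bound with $g$ replaced by $\max\{(1+g)/(2\gamma),2-\gamma\}+3\kappa$. This map is a contraction of ratio less than $1/2$, and its fixed point for $\kappa=0$ is $\gamma_*$. Finitely many iterations from $g=1$ finish the proof.
\end{proof}

\begin{prop}\label{prop:sharp}
There is $c_2>0$ such that, w.o.p.,
\[
\sum_{x\le NS}(\eta_x-\xi_x^\alpha)+\sum_{x>NS}(\xi_x^\beta-\eta_x)\le N^{1-c_2},\qquad\sup_{t\le3N}|S_t-S_0|\le N^{-c_2}.
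\]
\end{prop}

\begin{proof}
Take $\kappa>0$ small, $K=\lceil N^\kappa\rceil$ and $r_i=\alpha+i\Delta/K$. For $0<i<K$ let $k_i$ be an optimal cut for the level $r_i$. Put $i(x)=\#\{i:k_i<x\}$ and $\rho_x=r_{i(x)}$. The profile $\rho$ is nondecreasing and is constant on at most $K$ intervals.

If $x$ is misplaced for no level, then $\eta_x$ lies between the values at $x$ of the processes of levels $r_{i(x)}$ and $r_{i(x)+1}$. By Lemma \ref{lem:inv}, \eqref{eI} and concentration under each $\nu_{r_i}$, w.o.p.
\[
\sum_x|\eta_x-\xi^{\rho_x}_x|\lesssim N^{1-\kappa}.
\]
Changing one site changes $\mc J$ by $O(1)$, and the pairs straddling a given point contribute $O(N^{2-\gamma}\log N)$ to $\mc J$. Using concentration on each interval, we get w.o.p.
\begin{equation}\label{stair}
\max_k\Big|\sum_{x\le k}(\eta_x-\rho_x)\Big|+\Big|\mc J(\eta)-\sum_xj(\rho_x)\Big|\lesssim N^{1-\kappa}.
\end{equation}

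Let $\mc A=\sum_{x<y}(\eta_x-\alpha)(\beta-\eta_y)$. By \eqref{stair}, replacing $\eta$ by $\rho$ changes $\mc A$ by $O(N^{2-\kappa})$. Since $\rho$ is monotone and $j(r)-j(\alpha)=m(r-\alpha)(\beta-r)$, we obtain
\begin{equation}\label{JA}
\mc J(\eta)-Nj(\alpha)\ge m\max(\mc A,0)/N-CN^{1-\kappa}.
\end{equation}
With $\Phi=\sum_x(\eta_x-\alpha)$, we have $\mc A=\Delta\Theta(\eta)-\Phi^2/2+\text{const}+O(N)$. Also $0\le\Phi\le\Delta N$ w.o.p., up to $O(N^{2/3})$.

Consider a time step $\tau=N^{1-\kappa}$. During it, w.o.p., $\Phi$ changes by $O(\tau)$ and $\mc A$ by $O(N\tau)$. By \eqref{cur},
\[
\mc A_\tau-\mc A_0=(\Delta N-\Phi_0)Q^-_\tau(\eta)-\Phi_0Q^+_\tau(\eta)-\Delta\int_0^\tau\mc J\,du+O(\tau N^{1-\kappa}).
\]
Use $Q^-(\eta)\le Q^-(\xi^\alpha)$, $Q^+(\eta)\ge Q^+(\xi^\beta)$, Lemma \ref{lem:cur} and \eqref{JA}. This gives
\[
\mc A_\tau\le(1-m\Delta\tau/N)\mc A_0+C\tau N^{1-\kappa}.
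\]
Iterating up to time $N^{1+\kappa}$ and using stationarity, we find $\mc A\lesssim N^{2-\kappa}$ w.o.p.

The nonnegative sums $\sum_{x\le NS}(\rho_x-\alpha)$ and $\sum_{x>NS}(\beta-\rho_x)$ differ by $O(N^{1-\kappa})$, by the definition of $S$. Their product is at most $\mc A+O(N^{2-\kappa})$. Hence both are $O(N^{1-\kappa/2})$, which with \eqref{stair} proves the first claim.

It follows that $\Theta(\eta)=\frac{N^2}2(\alpha+\Delta(1-S)^2)+O(N^{2-\kappa/2})$. By \eqref{cur} and \eqref{JA}, $\Theta(\eta)$ increases by at most $CN^{2-\kappa}$ in time $3N$. So $S_t\ge S_0-CN^{-\kappa/4}$. The opposite inequality follows by symmetry.
\end{proof}

Proposition \ref{prop:sharp} implies Theorem \ref{thm}(i). We also need the density on shorter intervals.

\begin{cor}\label{cor:block}
Fix $\ve,\delta,\omega>0$ and let $\ell=\lceil N^{\gamma_*+\omega}\rceil$. W.o.p., if $S\ge3\ve/2$, then the averages of $\eta$ and of $\xi^\alpha$ over every interval of length $\ell$ in $[1,\ve N]$ are within $\delta$ of $\alpha$.
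\end{cor}

\begin{proof}
Take a fixed level $r\in(\alpha,\beta)$ with $r<\alpha+\delta/2$. By Proposition \ref{prop:sharp}, there are at least $cN$ negative sites in $(\ve N,NS]$. By Lemma \ref{lem:inv} with $\kappa$ small, there are then $O(N^{\gamma_*+\omega/2})=o(\ell)$ positive sites in $[1,\ve N]$. Apart from these sites, $\xi^\alpha\le\eta\le\xi^r$.
\end{proof}

\section{The replacement lemma}\label{sec:RL}

\begin{prop}\label{prop:RL}
For every $\ve>0$,
\[
\lim_{N\to\infty}\EE\Big[\big|N^{\gamma-1}\lambda^--\Delta A(S^{1-\gamma}-1)\big|\,\mathbf 1_{\{S\ge3\ve\}}\Big]=0 .
\]
The same holds for $\lambda^+$ with $1-S$ in place of $S$.
\end{prop}

Fix a small $\omega>0$ with $\omega<\gamma-1$ and $3\gamma\omega<c_2$. Put $M=N^{1-\omega}$ and $\ell=\lceil N^{\gamma_*+\omega}\rceil$. Let $L$ be an integer with
\begin{equation}\label{L}
\ell^\gamma=o(L),\qquad L\le N^{1-3\omega}.
\end{equation}
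We may assume that the event $\{S_0\ge2\ve\}$ has probability at least $N^{-10}$. Until Subsection \ref{sec:end} we condition on it.

Below, $\zeta$ is either $\eta$ or $\xi^\alpha$ at a time $t\in(0,3N]$. We write $\bar\zeta=\zeta-\alpha$, and $\|\cdot\|$ for the $L^2$ norm. The law of $\zeta$ evolves by its own generator. By Proposition \ref{prop:sharp}, the conclusion of Corollary \ref{cor:block} holds w.o.p. at each of these times.

\subsection{Estimates on Dirichlet forms}
Let $\mu^n$ be the law of $(\zeta_1,\dots,\zeta_n)$, and let $H_n$ be its relative entropy with respect to $\nu_\alpha$. Define
\[
B_n=\big\|\EE[\bar\zeta_n\,|\,\zeta_1,\dots,\zeta_{n-1}]\big\|,\qquad h^n_{x,y}=\big\|\sqrt{\mu^n\circ\sigma^{x,y}}-\sqrt{\mu^n}\big\|_{\ell^2}.
\]
By the chain rule for entropy, $H_n-H_{n-1}\asymp B_n^2$.

\begin{lem}\label{lem:hell}
Let $x<y\le n$.
\begin{enumerate}
\item[(a)] $h^n_{x,y}$ is nondecreasing in $n$, and $h^n_{x,y}\le2\sum_{x\le k<y}h^n_{k,k+1}$.
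\item[(b)] If $Z$ depends only on the sites of $[1,n]\setminus\{x,y\}$, then $|\EE[Z(\zeta_x-\zeta_y)]|\le\|Z\|h^n_{x,y}$.
\item[(c)] Let $k\le n$ and $D\subset[1,n]$. The norm $\|\EE[\bar\zeta_k|\zeta_D]\|$ changes by at most $3h^n_{x,y}$ when the transposition $(x\,y)$ is applied to $k$ and $D$.
\end{enumerate}
\end{lem}

\begin{proof}
The Hellinger distance decreases under projections and satisfies the triangle inequality, which gives (a). For (b), write the expectation as $\frac12\sum Z(\zeta_x-\zeta_y)(\mu^n-\mu^n\circ\sigma^{x,y})$ and use Cauchy--Schwarz.

For (c), let $f$ be the restriction of $\sqrt{\mu^n}$ to an atom of $\sigma(\zeta_D)$. The norm in question is the $\ell^2$ norm, over the atoms, of $\langle f,\bar\zeta_kf\rangle/\|f\|_{\ell^2}$. This function of $f$ has gradient of norm at most $3$.
\end{proof}

We use the weights
\[
w_n=\Big[\Big(\frac L{L+n}\Big)^{10}+\frac{L^{2+\omega}}{(L+n)^{1+\gamma}}\Big]e^{-n/M},\qquad\bar w_n=\sum_{n\le k<N}w_k .
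\]
They satisfy $w_n\asymp1$ for $n\le L$, and
\[
0\le w_n-w_{n+1}\lesssim w_n/L,\qquad\sum_nw_n\lesssim L,\qquad\sum_nnw_n\lesssim L^2 .
\]
Also $\bar w_n\lesssim Mw_n$, and $\bar w_{n+L}\gtrsim Lw_n$ for $n\le N/2$. Indices $n>M\log^2N$ carry weight $O(N^{-k})$ for every $k$. We omit errors of this size from now on.

Given a constant $R$, call a pair $x<y$ \emph{short} if $y-x\le R$, \emph{medium} if $R<y-x\le M$, and \emph{long} otherwise. For every $y$,
\begin{equation}\label{W}
\sum_{n<y}w_n\sum_{1\le x\le n,\ (x,y)\text{ medium}}s(y-x)\lesssim(R^{1-\gamma}+L^{-\omega})\,w_y .
\end{equation}
Indeed, the terms with $n\ge y/2$ or $y\le2L$ have $w_n\lesssim w_y$, and they contribute $O(w_y\sum_{z>R}zs(z))$. The other terms contribute $O(e^{-y/M}L^2y^{-1-\gamma})=O(L^{-\omega}w_y)$.

Finally put
\begin{gather*}
\mc I_n=\big\|\EE[\bar\zeta_1|\zeta_2,\dots,\zeta_n]\big\|^2+\sum_{x<y\le n}s(y-x)(h^n_{x,y})^2,\qquad\mc B=\sum_nw_nB_n^2,\\
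\mc D=\big\|\EE[\bar\zeta_1|\zeta_2,\dots,\zeta_L]\big\|^2+\sum_{x<y\le N/2}w_y\,s(y-x)(h^{y+L}_{x,y})^2 .
\end{gather*}
By monotonicity in $n$, we have $\sum_nw_n\mc I_n\gtrsim L\mc D$.

\subsection{The entropy estimate}

\begin{lem}\label{lem:ent}
Let $\mathfrak s=\min\{LM^{-\gamma},L^3M^{-2\gamma}\}+L^{2+\omega-\gamma}M^{-\gamma}$. Then
\[
\frac1N\int_N^{3N}(\mc B+L\mc D)\,dt\lesssim L\mathfrak s .
\]
\end{lem}

\begin{proof}
\emph{Step 1: entropy production.} Fix $x\le n$ and $y\notin[1,n]$. If $y\notin\Lambda_N$, read $\zeta_y$ as the density of its reservoir. Let $\mc G=\sigma(\zeta_k:k\le n,\,k\ne x)$ and
\[
\su=\EE[\bar\zeta_x|\mc G],\qquad\sv=\EE[\bar\zeta_y|\mc G],\qquad\sw=\EE[\bar\zeta_y|\zeta_1,\dots,\zeta_n],\qquad\theta=\log\frac{(\alpha+\su)\beta}{(\beta-\su)\alpha}.
\]
Filling the site $x$ changes $\log(d\mu^n/d\nu_\alpha)$ by $\theta$.

By the inequality $\log z\le2(\sqrt z-1)$, jumps from $k$ to $k'$ inside $[1,n]$ contribute at most
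\[
p(k'-k)\big(\EE[\zeta_{k'}-\zeta_k]-\tfrac12(h^n_{k,k'})^2\big)
\]
to $dH_n/dt$. Since $\sum_{y\in\mathbb Z}(p(y-x)-p(x-y))=0$, the linear terms can be assigned to the pairs that leave $[1,n]$. Thus
\begin{gather*}
\frac{dH_n}{dt}\le-\frac12\sum_{x<y\le n}s(y-x)(h^n_{x,y})^2+\sum_{1\le x\le n}\ \sum_{y\notin[1,n]}T_{x,y},\\
T_{x,y}=\EE\Big[(p(y-x)-p(x-y))\su+\theta\big(p(x-y)(1-\zeta_x)\zeta_y-p(y-x)\zeta_x(1-\zeta_y)\big)\Big].
\end{gather*}
We have $\su=(\alpha+\su)\beta(1-e^{-\theta})=(\beta-\su)\alpha(e^\theta-1)$. Therefore
\begin{equation}\label{T}
\begin{split}
T_{x,y}={}&p(y-x)\,\EE\big[\zeta_x\big(\theta\sw-\beta(e^{-\theta}-1+\theta)\big)\big]\\
&+p(x-y)\,\EE\big[(1-\zeta_x)\big(\theta\sw-\alpha(e^\theta-1-\theta)\big)\big].
\end{split}
\end{equation}
For $y\le0$ we have $\sw=0$, so $T_{x,y}\le-c\,s(y-x)\|\su\|^2$. Keeping only the pair $(1,0)$ among these,
\begin{equation}\label{dH}
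\frac{dH_n}{dt}\le-c\,\mc I_n+\sum_{x\le n<y}T_{x,y}.
\end{equation}

\emph{Step 2: three bounds on $T_{x,y}$.} We have $(\beta-\su)\theta^++(\alpha+\su)\theta^-\lesssim|\su|$. So, conditionally on $\mc G$, the integrand in the definition of $T_{x,y}$ is at most $Cs(y-x)|\su|$. This gives the first bound below, and maximizing over $\theta$ in \eqref{T} gives the second:
\begin{equation}\label{T12}
T_{x,y}\le Cs(y-x)\|\su\|,\qquad T_{x,y}\le Cs(y-x)\|\sw\|^2 .
\end{equation}

Now let $\delta\le\alpha/2$. On $\{|\su|\le\delta\}$, insert $\sw=\su+(\sw-\su)$ and $\theta=\su/\chi+O(\su^2)$ in \eqref{T}. On the complement use the conditional bound just mentioned. We obtain, with $C$ independent of $\delta$,
\begin{equation}\label{T3}
\begin{split}
T_{x,y}\le{}&-\frac\Delta{2\chi}\big(p(y-x)-p(x-y)\big)\|\su\|^2\\
&+Cs(y-x)\Big(\delta\|\su\|^2+\delta^{-1}\|\sw-\su\|^2+\PP(|\su|>\delta)\Big).
\end{split}
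\end{equation}
The first term is the transport of entropy at speed $v$.

\emph{Step 3: short pairs.} Let $n>R$ and $h_n=\sum_{|k-n|\le R}h^{k+1+L}_{k,k+1}$. Then $\sum_nw_nh_n^2\lesssim\mc D$. By Lemma \ref{lem:hell},
\[
\|\su\|=B_n+O(h_n),\qquad\|\sw\|=B_{n+1}+O(h_n),\qquad\|\su-\sv\|\lesssim h_n .
\]
Since $\sv=\EE[\sw|\mc G]$, it follows that
\[
\|\sw-\su\|^2=\|\sw\|^2-\|\sv\|^2+\|\sv-\su\|^2\le B_{n+1}^2-B_n^2+Ch_n(B_n+B_{n+1}+h_n).
\]
Summation by parts gives $\sum_{n>R}w_n(B_{n+1}^2-B_n^2)\le C\mc B/L$.

To bound $\PP(|\su|>\delta)$, let $\bar\zeta^\ell$ be the average of $\bar\zeta$ over $(n,n+\ell]$. By Corollary \ref{cor:block} and Markov's inequality, $|\EE[\bar\zeta^\ell|\mc G]|\le\delta/2$ w.o.p. By Lemma \ref{lem:hell}(b),
\[
\PP(|\su|>\delta)\lesssim\big\|\su-\EE[\bar\zeta^\ell|\mc G]\big\|^2\le\frac1\ell\sum_{n<k\le n+\ell}(h^k_{x,k})^2 .
\]
The sum of the right side over $n$, with weights $w_n$, is $O(\ell^\gamma\mc D)$. For $\gamma<2$ this follows from $s(z)\gtrsim z^{-1-\gamma}$, and for $\gamma=2$ from Lemma \ref{lem:hell}(a). By \eqref{L} it is $o(L)\mc D$.

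For $n\le R$ use the second bound in \eqref{T12}, with $\|\sw\|\le B_y$. By Lemma \ref{lem:hell}(a),(c), $B_y^2\lesssim\mc D$ for all $y\le2R$.

The sum of $p(y-x)-p(x-y)$ over the short pairs with $x\le n<y$ tends to $m$ as $R\to\infty$, for $n>R$. The sum of $s(y-x)$ over these pairs stays bounded. Choose $\delta$ small, and then $R$ large. By \eqref{T3} and Young's inequality, the short pairs contribute to $\sum_nw_n\,dH_n/dt$ at most
\[
-\frac{v}{8\chi}\mc B+o(L)\mc D .
\]

\emph{Step 4: the other pairs.} For medium pairs use the second bound in \eqref{T12}, $\|\sw\|\le B_y$ and \eqref{W}. Their contribution is at most $C(R^{1-\gamma}+L^{-\omega})\mc B$, which is absorbed if $R$ is large.

For a given $n$ the long pairs, which include those with $y\ge N$, contribute at most $CnM^{-\gamma}$ by the second bound. By Lemma \ref{lem:hell}, $\|\su\|\le B_n+C(n\mc I_n)^{1/2}$. So by the first bound they also contribute at most
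\[
\ve'(B_n^2+\mc I_n)+C_{\ve'}n^3M^{-2\gamma}
\]
for any $\ve'>0$. Moreover $\sum_nw_n\min\{nM^{-\gamma},n^3M^{-2\gamma}\}\lesssim L\mathfrak s$.

Let $\mc H=\sum_nw_nH_n$. Summing \eqref{dH}, we have shown that
\[
\frac{d\mc H}{dt}\le-c(\mc B+L\mc D)+CL\mathfrak s .
\]
Also $\mc H=\sum_n\bar w_n(H_n-H_{n-1})\lesssim M\mc B$, and $\mc H\lesssim N^3$ initially. Gronwall's inequality gives $\mc H\lesssim ML\mathfrak s$ at time $N$. Integrating from $N$ to $3N$ proves the lemma.
\end{proof}

\subsection{From entropy to discrepancies}
Let $d_x=\EE[\eta_x-\xi^\alpha_x]\ge0$. The bound $d_x\lesssim B_x(\eta)+B_x(\xi^\alpha)$ is too weak for our purpose. We use instead that the linear part of the flux of discrepancies has a favourable sign.

\begin{lem}\label{lem:lin}
Let $\mc E(L)=LM^{-\gamma}+L^{-1/4}\mathfrak s^{1/2}$. Then
\[
\frac1N\int_{2N}^{3N}\sum_{x\le L}\Big(a_x+\frac1L\Big)d_x\,dt\lesssim\mc E(L).
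\]
\end{lem}

\begin{proof}
We first claim that, for fixed $z\ge1$ and coefficients $|g_x|\le w_x$,
\begin{equation}\label{quad}
\Big|\sum_xg_x\EE[\bar\zeta_x\bar\zeta_{x+z}]\Big|\lesssim L^{1/4}(\mc B+L\mc D)^{1/2}+\mc B+L\mc D .
\end{equation}
Let $k=\lfloor\sqrt L\rfloor$. Write $\bar\zeta_{x+z}$ as the average of $\bar\zeta$ over the next $k$ sites plus a sum of gradients. The sum in \eqref{quad} becomes
\[
\frac1k\sum_i\EE[Z_i'\bar\zeta_i]+\sum_i\EE[Z_i(\zeta_i-\zeta_{i+1})].
\]
Here $Z_i$ and $Z_i'$ are linear combinations of the $\bar\zeta_x$ with $i-z-k\le x<i$, with coefficients $O(w_i)$.

Split each $\bar\zeta_x$ into its conditional mean given the preceding sites and a martingale difference. This gives
\[
\|Z_i\|^2+\|Z_i'\|^2\lesssim w_i^2k\Big(1+\sum_{i-z-k\le x<i}B_x^2\Big).
\]
We have $|\EE[Z'_i\bar\zeta_i]|\le\|Z_i'\|B_i$, and Lemma \ref{lem:hell}(b) applies to the gradient terms. By Cauchy--Schwarz the total is at most $C(\mc B^{1/2}/k+\mc D^{1/2})(kL+k^2\mc B)^{1/2}$. This proves \eqref{quad}.

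Now let $\mc K=\sum_nw_n\sum_{x\le n}d_x=\sum_x\bar w_xd_x$. The left reservoir contributes $-\sum_x\bar w_xa_xd_x$ to $d\mc K/dt$. A pair $x\le n<y=x+z$ contributes $-w_n$ times the difference between the mean currents of $\eta$ and of $\xi^\alpha$ from $x$ to $y$.

This difference is at least $-s(z)d_y$ for a medium pair, and at least $-s(z)$ for a long pair. For a short pair it equals
\[
(\beta p(z)+\alpha p(-z))d_x-(\alpha p(z)+\beta p(-z))d_y-(p(z)-p(-z))\EE[\bar\eta_x\bar\eta_y-\bar\xi^\alpha_x\bar\xi^\alpha_y].
\]
After summation over short pairs and over $n$, the coefficient of $d_x$ is at least $vw_x/2$, for $R$ and $N$ large. The medium pairs are absorbed by \eqref{W}. The long pairs give $O(L^2M^{-\gamma})$. Hence
\[
\frac{d\mc K}{dt}\le-\sum_x\bar w_xa_xd_x-\frac v4\sum_xw_xd_x+f(t),
\]
where $f\ge0$ collects the long pairs and the quadratic terms.

Apply \eqref{quad} and Lemma \ref{lem:ent} to both processes, and note that $\mathfrak s\lesssim LM^{-\gamma}$. We get $\int_N^{3N}f\,dt\lesssim NL\mc E(L)$. Since $\mc K\lesssim M\sum_xw_xd_x$, Gronwall's inequality gives $\mc K\lesssim NL\mc E(L)$ at time $2N$. Integrate from $2N$ to $3N$, and recall that $w_x\gtrsim1$ and $\bar w_x\gtrsim L$ for $x\le L$.
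\end{proof}

\subsection{Proof of Proposition \ref{prop:RL}}\label{sec:end}
By Proposition \ref{prop:sharp}, w.o.p. $S_t\ge3\ve$ implies $S_0\ge2\ve$ for $t\le3N$. By stationarity, Lemma \ref{lem:lin} therefore holds without time average and without conditioning, with
\[
d_x=\EE\big[(\eta_x-\xi_x^\alpha)\mathbf 1_{\{S\ge3\ve\}}\big].
\]
Let $L_2=\lfloor N^{1-3\omega}\rfloor$. It satisfies \eqref{L} for small $\omega$, because $\gamma\gamma_*<1$. We have
\[
\mc E(L_2)\lesssim N^{1-\gamma-\omega}+N^{1/4-\gamma/2+\omega}.
\]
We claim that $\sum_{x\le L_2}a_xd_x=o(N^{1-\gamma})$ if $\omega$ is small. For $\gamma<3/2$ this follows from the last display.

For $\gamma\ge3/2$ we have $\gamma\gamma_*\le3/4$, so $L_1=\lfloor N^{7/9}\rfloor$ also satisfies \eqref{L}. Then
\[
\sum_{x\le L_1}a_xd_x\lesssim\mc E(L_1)\lesssim L_1^{5/4}M^{-\gamma}+L_1^{3/4+\omega/2-\gamma/2}M^{-\gamma/2}\lesssim N^{35/36-\gamma+2\omega}.
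\]
Since $a_x\lesssim x^{-\gamma}$,
\[
\sum_{L_1<x\le L_2}a_xd_x\lesssim L_1^{-\gamma}L_2\,\mc E(L_2)\lesssim N^{1-7\gamma/9}\big(N^{1-\gamma}+N^{1/4-\gamma/2+\omega}\big).
\]
Both bounds are $o(N^{1-\gamma})$, which proves the claim.

By Proposition \ref{prop:sharp}, on $\{S\ge3\ve\}$ the sites $L_2<x\le NS$ contribute $O(L_2^{-\gamma}N^{1-c_2})=o(N^{1-\gamma})$ to $\lambda^-$. To the right of $NS$ we may replace $\eta$ by $\xi^\beta$, with an error of the same order. Finally $a_x=(\gamma-1)Ax^{-\gamma}+o(x^{-\gamma})$. Concentration under $\nu_\alpha$ and $\nu_\beta$ then gives, w.o.p.,
\[
\sum_{x>NS}a_x(\xi^\beta_x-\xi^\alpha_x)=N^{1-\gamma}\big(\Delta A(S^{1-\gamma}-1)+o(1)\big).
\]
The statement for $\lambda^+$ follows by symmetry. \qed

\section{Fluctuations of the boundary currents}\label{sec:fluct}

In this section $\xi=\xi^\alpha$, $\bar\xi=\xi-\alpha$, $\mc L$ is the generator of $\xi$, and $\bar Q_t$ is the centred version of $Q^-_t(\xi)$. Let $\varphi^-$ be the centred solution of $\mc L\varphi^-=\sum_xa_x\bar\xi_x$. Then
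\[
\mc M^-_t=\bar Q_t+\varphi^-(\xi(t))-\varphi^-(\xi(0))
\]
is a martingale.

Filling the site $x$ lowers $\varphi^-$ by $g_x(\xi)\in[0,1]$, the probability that a second class particle started at $x$ leaves through the left reservoir. Hence $|\varphi^-|\le N$ always, and $|\varphi^-|\le N^{2/3}$ w.o.p. The jumps of $\mc M^-$ are bounded. Also
\[
\langle\varphi^-,-\mc L\varphi^-\rangle_{\nu_\alpha}=\chi\sum_xa_x\EE g_x\lesssim1 .
\]
Define $\varphi^+$ and $\mc M^+$ in the same way from $Q^+(\xi^\beta)$, and let $\mc M=\mc M^-+\mc M^+$. For all $\gamma$ we have $\EE\langle\mc M\rangle_t\lesssim t$.

\begin{prop}\label{prop:clt}
If $\gamma=2$, then $N^{-2}\langle\mc M\rangle_{tN^2}\to2\chi vt$ in $L^1$ for each $t$.
\end{prop}

We first prove that fluctuations are transported at speed $v$.

\begin{lem}\label{lem:transp}
Let $\gamma=2$, $\ell=N^{3/4}$ and $\tau\le\tau_*=(N-3\ell)/v$. Put $X_\tau=\sum_{x\le v\tau}\bar\xi_x(\tau)$. Then $\|\bar Q_\tau-X_\tau\|\lesssim N^{7/16}$.
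\end{lem}

\begin{proof}
Let $\psi$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $G_u(x)=\psi((x-\ell-vu)/\ell)$ and $Y_u=\sum_xG_u(x)\bar\xi_x(u)$. Both $Y_0$ and $Y_\tau-X_\tau$ have variance $O(\ell)$.

By Dynkin's formula, $Y_\tau-Y_0-\bar Q_\tau$ is a martingale of variance $O(\tau\ell^{-1}\log\ell)$, plus the time integral of
\[
\sum_xe_x\bar\xi_x-\sum_{z\ge1}\sum_xf_z(x)\bar\xi_x\bar\xi_{x+z}.
\]
Here $f_z(x)=(p(z)-p(-z))(G(x+z)-G(x))$ and
\[
e_x=\partial_uG(x)+\sum_zp(z)\big[\beta(G(x+z)-G(x))-\alpha(G(x)-G(x-z))\big].
\]
The first order terms in $e$ cancel because $v=m\Delta$. So $\|e\|_{\ell^2}\lesssim\ell^{-3/2}\log\ell$. Also $\|f_z\|_{\ell^2}\lesssim z^{-2}\ell^{-1/2}$.

Let $k=\lfloor\sqrt\ell\rfloor$. By stationarity and Cauchy--Schwarz in time, the linear term and the terms with $z>k$ contribute a variance $O(\tau^2\ell^{-5/2})$. For $z\le k$, replace $\bar\xi_{x+z}$ by the average of $\bar\xi$ over $(x+k,x+2k]$. The averaged terms contribute $O(\tau^2/(k\ell))=O(N^{7/8})$.

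The error in this replacement is $V_u=\sum_i(\xi_i-\xi_{i+1})Z_i$, where $Z_i$ depends on sites to the left of $i$ and $\sum_i\|Z_i\|^2\lesssim k/\ell$. For a stationary Markov chain one has \cite[Lemma 4.3]{CLO}
\[
\EE\Big(\int_0^\tau V_u(\xi(u))\,du\Big)^2\lesssim\int_0^\tau\sup_f\big\{2\langle V_u,f\rangle-\langle f,-\mc Lf\rangle\big\}\,du .
\]
Since $s(1)>0$, the supremum is $O(k/\ell)$. This term therefore contributes $O(N^{5/8})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:clt}]
Let $\mc N=\sum_x\bar\xi_x(0)$. The covariance of a functional of the process with $\mc N$ equals $\chi$ times the sum over $x$ of its mean change when the site $x$ is filled at time $0$.

Lemma \ref{lem:transp} at time $\tau_*$, together with conservation of mass, shows that the centred version of $-Q^+_{\tau_*}(\xi)$ is within $O(N^{7/16})$ of $\mc N$ in $L^2$. Taking the covariance with $\mc N$, the probabilities of leaving through the right reservoir sum to $N-O(N^{15/16})$. So $\sum_x\EE g_x\lesssim N^{15/16}$. By the Efron--Stein inequality, $\|\varphi^-\|\lesssim N^{15/32}$.

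Take $\tau=N^{31/32}$. Then $\|\mc M^-_\tau-X_\tau\|=o(\sqrt\tau)$. By symmetry the same holds for $\mc M_\tau^+$ and $X'_\tau=\sum_{x\ge N-v\tau}(\xi^\beta_x(\tau)-\beta)$.

Let $k_x$ be the probability, given the initial configuration, that a second class particle started at $x$ is in $[1,v\tau]$ at time $\tau$. Since $\mathrm{Cov}(\bar Q_\tau,\mc N)\le0$, Lemma \ref{lem:transp} gives
\[
\chi\sum_x\EE k_x=\mathrm{Cov}(X_\tau,\mc N)\lesssim N^{15/16}=o(\tau).
\]
Let $\mc F_0$ be the initial $\sigma$-field. By Efron--Stein, for Lipschitz $f$ the variance of $\EE[f(X_\tau/\sqrt\tau)|\mc F_0]$ tends to zero. Since $\EE X_\tau^4\lesssim\tau^2$, we get
\[
\EE[X_\tau|\mc F_0]/\sqrt\tau\to0\ \text{ in }L^2,\qquad\EE[X_\tau^2|\mc F_0]/\tau\to\chi v\ \text{ in }L^1 .
\]
The same holds for $X'_\tau$.

The conditional covariance of $X_\tau$ and $X_\tau'$ is the conditional mean of the joint bracket of their Doob martingales. By Chebyshev's inequality, a second class particle travels a distance $N/4$ within time $\tau$ with probability $O(\tau N^{-2}\log N)$, in any environment. So the clocks with both endpoints at least $N/3$ contribute $o(\tau)$ to the bracket of the first martingale. Likewise those with both endpoints at most $2N/3$ contribute $o(\tau)$ to the bracket of the second. The remaining clocks have total rate $O(1/N)$ and produce bounded jumps. By Cauchy--Schwarz, the conditional covariance is $o(\tau)$ in $L^1$.

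Thus $\EE[\mc M_\tau^2|\mc F_0]/\tau\to2\chi v$ in $L^1$, and $\mc M_\tau^2/\tau$ is uniformly integrable. Apply the martingale central limit theorem to $(\mc M_{k\tau})_k$. Between these times $\mc M$ oscillates by $o(N)$ w.o.p. Hence $N^{-1}\mc M_{tN^2}$ converges to a Brownian motion of variance $2\chi v$.

Its jumps are $O(1/N)$, so its bracket converges in probability \cite[Chapter VIII, \S3]{JS}. The means converge too, since $\EE\langle\mc M\rangle_1=\EE\mc M_\tau^2/\tau$. This gives convergence in $L^1$.
\end{proof}

\section{Tightness and characterization of limit points}\label{sec:limit}

Let
\[
Z=S-\frac{\varphi^-(\xi^\alpha)+\varphi^+(\xi^\beta)}{\Delta N}.
\]
It is bounded. W.o.p., $|Z-S|\lesssim N^{-1/3}$ and $S$ is within $O(N^{-1/3})$ of $[0,1]$. By \eqref{dec},
\begin{equation}\label{Z}
\Delta N(Z_t-Z_0)=-\mc M_t+U_t^--U_t^+ .
\end{equation}
Let $\Gamma$ be the intensity of the sum of the squared jumps of the right side. Then $\EE\Gamma\lesssim1$. Stationarity of $(Z-1/2)^2$ gives
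\begin{equation}\label{virial}
\EE\big[(1-2Z)(\lambda^--\lambda^+)\big]=\frac{\EE\Gamma}{\Delta N}.
\end{equation}
By Proposition \ref{prop:RL}, both $\EE[\lambda^-;S>1/4]$ and $\EE[\lambda^+;S<3/4]$ are $O(N^{1-\gamma})$. On the complementary events the corresponding terms of \eqref{virial} are w.o.p. at least $\lambda^\mp/3$. Hence
\begin{equation}\label{apriori}
\EE[\lambda^-+\lambda^+]\lesssim N^{1-\gamma}.
\end{equation}

\subsection{The case $\gamma<2$}
Multiply \eqref{virial} by $N^{\gamma-1}$. The right side tends to zero. On $\{\ve\le S\le1-\ve\}$, Proposition \ref{prop:RL} allows us to replace the integrand by $\Delta(1-2S)b(S)$, which is positive except at $S=1/2$.

On $\{S<\ve\}$, Proposition \ref{prop:sharp} shows that the sites $x\ge N/2$ make $N^{\gamma-1}\lambda^-\ge c$ w.o.p., with $c>0$ independent of $\ve<1/4$. On the same event $N^{\gamma-1}\lambda^+$ can be replaced by a quantity $O(\ve)$. The event $\{S>1-\ve\}$ is symmetric. Taking $\ve$ small, we conclude that $S\to1/2$ in probability. This proves (ii).

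\subsection{The case $\gamma=2$}
Let $F\in\mc C$, extended to a $C^3$ function on $\mathbb R$. The jumps of $Z$ are $O(1/N)$. By \eqref{Z}, \eqref{apriori} and Taylor's formula, $F(Z_{tN^2})-F(Z_0)$ equals a martingale plus
\begin{equation}\label{ito}
\frac N\Delta\int_0^t\big[F'(Z)(\lambda^--\lambda^+)\big](uN^2)\,du+\frac1{2\Delta^2N^2}\int_0^{tN^2}F''(Z_u)\,d\langle\mc M\rangle_u ,
\end{equation}
up to an error that vanishes in $L^1$, locally uniformly in $t$. The bracket of the martingale is dominated by $CN^{-2}\langle\mc M\rangle_{tN^2}$, up to a similar error.

Let $\phi_\ve$ be a continuous cutoff, with values in $[0,1]$, equal to $1$ on $[2\ve,1-2\ve]$ and to $0$ outside $[\ve,1-\ve]$. Within distance $2\ve$ of the boundary, $F'=O(\ve)$. By Proposition \ref{prop:RL} and \eqref{apriori}, the first integrand in \eqref{ito}, with its prefactor, is within $O(\ve)+o(1)$ in $L^1$ of $(\phi_\ve bF')(Z)$. This function is bounded uniformly in $\ve$.

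Together with Proposition \ref{prop:clt}, this shows that $F(Z_{tN^2})$ is tight with continuous limit points. Choosing $F$ strictly increasing, we get the same for $Z_{tN^2}$ and $S_{tN^2}$.

Any limit point is stationary. Pass to the limit in \eqref{ito} along a subsequence, and then let $\ve\to0$. Since $2\chi v/\Delta^2=\sigma^2$, the limit point satisfies Definition \ref{def:wall}. Lemma \ref{lem:unique} below proves (iii).

Finally suppose that $c_\pm=0$. By Proposition \ref{prop:RL} and \eqref{apriori}, $N\EE[Z\lambda^-]$ and $N\EE[(1-Z)\lambda^+]$ tend to zero. By Proposition \ref{prop:clt} and \eqref{apriori}, $\EE\Gamma\to2\chi v$. Also $\EE\lambda^-=\EE\lambda^+$ by \eqref{dec}. So \eqref{virial} gives $N\EE\lambda^-\to m\chi$. Therefore
\[
J_N=\chi\sum_{x<N}\big(p_+(x)-p_-(x)\big)-\EE\lambda^-=m\chi-\frac{m\chi}N+o\Big(\frac1N\Big),
\]
which is (iv). \qed

\appendix
\section{Uniqueness of the domain wall diffusion}\label{app}

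\begin{lem}\label{lem:unique}
All domain wall diffusions have the same law. Their one-time marginal has density proportional to $[q(1-q)]^\vartheta$.
\end{lem}

\begin{proof}
Let $\pi$ be the marginal. Stationarity gives
\[
\int\big(\tfrac{\sigma^2}2f'+bf\big)\,d\pi=0
\]
for every $f\in C^2([0,1])$ vanishing at $0$ and $1$. Test functions with compact support in $(0,1)$ show that $\pi$ has there a density proportional to $\exp(2\sigma^{-2}\int b)=[q(1-q)]^\vartheta$. For general $f$ this density contributes zero, by integration by parts. So $f'(0)\pi(\{0\})+f'(1)\pi(\{1\})=0$, and $\pi$ has no atoms.

Let $\lambda>0$. The equation $\frac{\sigma^2}2F''+bF'=\lambda F$ has a regular, or regular singular, point at each endpoint. By Frobenius' method it has a solution that is analytic at $0$, with $F(0)=1$ and $F'(0)=0$. This solution is increasing. By reflection there is a decreasing solution with the same properties at $1$.

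Given $g\in C_c^\infty(0,1)$, the Green function built from these two solutions gives $F\in\mc C$ with $\lambda F-\frac{\sigma^2}2F''-bF'=g$ on $(0,1)$. The process spends no time at the endpoints, so
\[
\EE\Big[\int_0^\infty e^{-\lambda u}g(\mathbf S_{t+u})\,du\,\Big|\,(\mathbf S_r)_{r\le t}\Big]=F(\mathbf S_t).
\]
Inverting the Laplace transform shows that the process is Markov, with a transition function that does not depend on the solution.
\end{proof}

\end{document}
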